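\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\bA}{\boldsymbol A}

\begin{document}

\title{Uniformly Conditioned Fourier Matrices and Riesz Bases for Multiband Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the best conditioning that nonuniform sampling can achieve when the frequencies fill $N$ bands. We prove that every union of $N$ bounded intervals has a Riesz basis of exponentials whose condition number is bounded in terms of $N$ alone. This makes the theorem of Kozma and Nitzan uniform in the lengths and positions of the intervals. For $M$ integer frequencies forming $N$ blocks, it gives Fourier matrices with $M+O_N(1)$ nodes and condition number $O_N(1)$. Our bound is doubly exponential in $N$, and we show that no bound smaller than $\sqrt{N-1}$ is possible.
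\end{abstract}

\section{Introduction}

Nonuniform Fourier matrices control the stability of trigonometric interpolation, sampling discretization and multichannel signal acquisition. Write $e(x):=\exp(2\pi i x)$. For finite sets of frequencies $\Omega\subset\Z$ and nodes $\X\subset[0,1)$, we consider the matrix
\begin{equation}\label{matrix}
\bA_{\Omega,\X}:=\big[e(jx):\ x\in\X,\ j\in\Omega\big].
\end{equation}
Its continuous counterpart, for a bounded set $S\subset\R$ and a countable set $\Lambda\subset\R$, is the sampling operator
\begin{equation}\label{operator}
\cA_{S,\Lambda}:L^2(S)\to\ell^2(\Lambda),\qquad
\cA_{S,\Lambda}\phi:=\Big(\int_S\phi(\xi)e(\xi\lambda)\,d\xi\Big)_{\lambda\in\Lambda}.
\end{equation}
For a matrix or operator $A$, let $\sigma_{\min}$ and $\sigma_{\max}$ be the infimum and supremum of $\|Av\|$ over unit vectors $v$, and let $\kappa(A):=\sigma_{\max}/\sigma_{\min}$ be the condition number. The operator \eqref{operator} is bounded and invertible exactly when $\{e(\lambda\,\cdot)\}_{\lambda\in\Lambda}$ is a Riesz basis of $L^2(S)$. In that case $\Lambda$ has density $|S|$, the least rate at which signals with spectrum $S$ can be stably sampled \cite{Landau}.

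If the frequencies form a single band, equispaced nodes give $\kappa=1$. Much is known about the loss when such nodes are perturbed or clustered \cite{AB,BDGY,Moitra,YT}. Chen, Lin and Zhang \cite{CLZ} recently obtained nearly optimal estimates in both cases by passing to periodic nonuniform sampling series. That kind of sampling goes back to Kohlenberg \cite{Kohlenberg}, who devised it for spectra with more than one band, and it is the standard tool for such spectra \cite{VB}. There a more basic question arises: is there \emph{any} well-conditioned choice of nodes at the minimal rate?

Even the existence of a Riesz basis was long open. It was proved for commensurable intervals in \cite{BK}, for two intervals in \cite{Seip}, and under other arithmetic conditions in \cite{Lev,LS}, before being settled in general.

\begin{theoremA}[Kozma and Nitzan \cite{KN}]\label{thmA}
For every finite union $S$ of bounded intervals there is $\Lambda\subset\R$ such that $\cA_{S,\Lambda}$ is bounded and invertible. If $S\subset[0,1]$, one can take $\Lambda\subset\Z$.
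\end{theoremA}

The constants in all of these results depend on the lengths and positions of the intervals. The same holds for the recent Kadec-type theorems for disconnected spectra \cite{ABM,AA}. Bounds independent of $S$ are known if one oversamples by a fixed factor \cite{NOU}, even by a factor $1+\varepsilon$ \cite{BV}. At the minimal rate, to our knowledge, no bound independent of the geometry was known even for two intervals.

\textbf{Multiband spectra.} Our main result shows that only the number of bands matters.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For every union $S$ of $N$ bounded intervals there is $\Lambda\subset\R$ such that $\cA_{S,\Lambda}$ is bounded and invertible, and
\[
\kappa(\cA_{S,\Lambda})\le K_N:=\exp(C^N).
\]
If the endpoints of $S$ are integers, then $\Lambda$ can be taken periodic with period $T_N:=2^N\,(100^N)!$.
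\end{theorem}

Each exponential has norm $|S|^{1/2}$ in $L^2(S)$. Hence $\sigma_{\min}\le|S|^{1/2}\le\sigma_{\max}$, and the Riesz bounds satisfy
\[
K_N^{-2}|S|\sum_{\lambda\in\Lambda}|c_\lambda|^2\le\Big\|\sum_{\lambda\in\Lambda}c_\lambda e(\lambda\,\cdot)\Big\|_{L^2(S)}^2\le K_N^{2}|S|\sum_{\lambda\in\Lambda}|c_\lambda|^2 .
\]
The intervals and gaps may be arbitrarily short or long, and may live on many different scales. Table \ref{table} compares Theorem \ref{main} with earlier results. Its proof does not use Theorem \ref{thmA}, so it also gives a new proof of the first assertion there.

\begin{table}[htbp]
\centering
\caption{Stable sampling of signals with spectrum $S\subset\R$.}\label{table}
\begin{tabular}{llll}
\hline
\textbf{Reference}&\textbf{Spectrum}&\textbf{Rate}&\textbf{Bound on $\kappa$}\\ \hline
\cite{NOU}&finite measure&$O(|S|)$&absolute\\
\cite{BV}&bounded&$(1+\varepsilon)|S|$&depends on $\varepsilon$\\
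\cite{Seip}&two intervals&$|S|$&depends on $S$\\
\cite{KN}&$N$ intervals&$|S|$&depends on $S$\\
\textbf{This paper}&$N$ intervals&$|S|$&depends only on $N$\\ \hline
\end{tabular}
\end{table}

The bases with integer frequencies in Theorem \ref{thmA} cannot be uniformly conditioned.

\begin{example}
Let $S$ be $[0,1)$ with an interval of length $\varepsilon$ removed, and let $\Lambda\subset\Z$ give a Riesz basis of $L^2(S)$. Some integer $n$ is missing from $\Lambda$. For $\phi=e(-n\,\cdot)1_S$, Parseval's identity gives $\|\cA_{S,\Lambda}\phi\|^2\le|S|-|S|^2=\varepsilon\|\phi\|^2$. Thus $\kappa^2\ge(1-\varepsilon)/\varepsilon$.
\end{example}

Some dependence on $N$ is to be expected, since there are bounded sets with no Riesz basis of exponentials \cite{KNO}, including countable unions of intervals \cite{Lee}. An elementary translation argument, in the spirit of \cite{KNO}, gives an explicit rate.

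\begin{theorem}\label{lower}
Let $N\ge2$ and $S_N:=\bigcup_{\nu=0}^{N-1}[\nu N,\nu N+N-1)$. If $\cA_{S_N,\Lambda}$ is bounded and invertible, then $\kappa(\cA_{S_N,\Lambda})\ge\sqrt{N-1}$.
\end{theorem}

\textbf{Fourier matrices with block frequencies.} A \emph{block} is a set $[a,b)\cap\Z$ with integer endpoints $a<b$. The periodic case of Theorem \ref{main} gives matrices whose conditioning does not depend on their size.

\begin{theorem}\label{matrices}
Let $\Omega\subset\Z$ be a union of $N$ blocks, and let $M=|\Omega|$.
\begin{itemize}
\item[(i)] If the endpoints of the blocks are multiples of $T_N$, there is $\X$ with $|\X|=M$ and $\kappa(\bA_{\Omega,\X})\le K_N$.
\item[(ii)] In all cases there is $\X$ with $M\le|\X|\le M+2NT_N$ and $\kappa(\bA_{\Omega,\X})\le K_N$.
\item[(iii)] If $N\ge2$ and $\Omega=(mS_N)\cap\Z$ for a positive integer $m$, then every $\X$ with $|\X|=M$ has $\kappa(\bA_{\Omega,\X})\ge\sqrt{N-1}$.
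\end{itemize}
\end{theorem}

Part (ii) is a Marcinkiewicz--Zygmund inequality in which the number of extra nodes is independent of $M$. It has the following consequence for approximation and quadrature.

\begin{corollary}\label{cor}
Let $\Omega$ and $\X$ be as in Theorem \ref{matrices}(ii), and let $\Pi_\Omega$ be the span of $\{e(j\,\cdot)\}_{j\in\Omega}$. If $f$ is continuous and $1$-periodic, and $P\in\Pi_\Omega$ is its least-squares fit on $\X$, then
\[
\Big|\int_0^1f-\int_0^1P\Big|\le\|f-P\|_{L^2[0,1]}\le(1+K_N)\inf_{Q\in\Pi_\Omega}\|f-Q\|_\infty .
\]
\end{corollary}

The proof of Theorem \ref{main} starts from a periodic nonuniform sampling set of the right density. Its sampling operator is usually singular: some frequencies have too few samples and others have too many. We then move all the nodes by small oscillating amounts. To first order, an oscillation of frequency $\theta$ couples the kernel at frequency $t$ to the cokernel at $t\pm\theta$. The strength of this coupling does not depend on how short the intervals involved are, which is the source of the uniformity. At most $N$ oscillations of graded sizes suffice to pair off the whole kernel with the whole cokernel.

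Several ingredients are borrowed. Folding the spectrum and using the level sets of its multiplicity is the starting point of \cite{KN}. The treatment of constant multiplicity by a matrix on each fiber is standard \cite{BK,GL,Kolountzakis}. Choosing a step that separates the phases is akin to decimation \cite{BDGY}, and our removal of end segments resembles Rauzy induction for interval exchanges.

Section \ref{sec2} folds the spectrum and constructs the coupling. Section \ref{sec3} proves Theorem \ref{main}, and Section \ref{sec4} proves the remaining statements. Section \ref{sec5} lists what is left open. Two pigeonhole arguments are given in the appendix.

\section{Coupling operators on folded spectra}\label{sec2}

\subsection{Preliminaries}

We call a quantity \emph{admissible} if it is at most $\exp(C^N)$ for some absolute constant $C$. We write $a\lesssim b$ if $a\le\Gamma b$ with $\Gamma$ admissible. Sums and products of admissible quantities are admissible, and so are their powers with exponent at most $C^N$. In particular, $r^{O(r)}$ is admissible when $r\le100^N$.

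Unions of intervals are considered up to null sets, and functions on them are extended by zero. Let $\T:=[-1/2,1/2)$. For $g\in L^2(\T)$, put
\[
\check g(n):=\int_\T g(t)e(nt)\,dt .
\]
The map $g\mapsto\check g$ is unitary onto $\ell^2(\Z)$.

Our basic perturbation lemma says that a small operator makes a partial isometry invertible if it couples the kernel to the cokernel.

\begin{lemma}\label{schur}
Let $\mathcal V,\mathcal G:H_1\oplus H_2\to H_1'\oplus H_2'$ be operators between Hilbert spaces. Suppose that $\mathcal V$ maps $H_1$ unitarily onto $H_1'$ and vanishes on $H_2$. Suppose also that $\|\mathcal G\|\le h$ with $h\ge1$, and that the block $\mathcal G_{22}:H_2\to H_2'$ is invertible with $\|\mathcal G_{22}^{-1}\|\le1$. If $0<\eta\le1/(16h^2)$, then $\mathcal V+\eta\mathcal G$ is invertible and
\[
\|(\mathcal V+\eta\mathcal G)^{-1}\|\le2/\eta .
\]
\end{lemma}

\begin{proof}
Let $\Delta=\diag(1,\eta^{-1/2})$ on both direct sums. Then
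\[
\Delta(\mathcal V+\eta\mathcal G)\Delta=
\begin{pmatrix}\mathcal V_{11}&0\\0&\mathcal G_{22}\end{pmatrix}
+\begin{pmatrix}\eta\mathcal G_{11}&\eta^{1/2}\mathcal G_{12}\\ \eta^{1/2}\mathcal G_{21}&0\end{pmatrix}.
\]
The first term has an inverse of norm at most $1$. The second has norm at most $\eta h+\eta^{1/2}h<1/2$. So the sum has an inverse of norm at most $2$, and $\|\Delta\|^2\le1/\eta$.
\end{proof}

The next two lemmas are forms of Dirichlet's approximation theorem. Their proofs are in Appendix A.

\begin{lemma}\label{dirichlet}
Let $S$ be a union of $N$ disjoint bounded intervals of positive length. There is an integer $r$ with $N\le r\le100^N$ such that
\begin{equation}\label{normal}
\frac r{|S|}\,S=\bigcup_{\nu=1}^N\big[b_{2\nu-1}+t_{2\nu-1},\ b_{2\nu}+t_{2\nu}\big),
\end{equation}
where $b_\nu\in\Z$, $|t_\nu|<1/5$ and $\sum_{\nu=1}^{2N}(-1)^\nu t_\nu=0$.
\end{lemma}

\begin{lemma}\label{bohr}
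Let $\Omega_0\subset\Z$ have at most $2r$ elements, let $R\ge2$ be an integer, and put $\gamma:=R^{-2r-1}/(4r^2)$. There is a real $y$ with $|y|<1/R$ such that
\[
\dist(jy,\Z)<1/R,\qquad\dist\big((j-j')y,\Z\big)\ge\gamma
\]
for all $j,j'\in\Omega_0$ with $j'\ne j$. The first inequality holds for every $j\in\Omega_0$.
\end{lemma}

\subsection{Folding the spectrum}\label{folding}

Replacing $(S,\Lambda)$ by $(cS,c^{-1}\Lambda)$ does not change the condition number. We may therefore assume that $S$ equals the right-hand side of \eqref{normal}, so that
\[
|S|=r=\sum_{\nu=1}^{2N}(-1)^\nu b_\nu .
\]
For $t\in\T$, define the fiber and its multiplicity by
\[
F(t):=\{j\in\Z:\ t+j\in S\},\qquad k(t):=|F(t)|.
\]
All fibers lie in $\Omega_0:=\Z\cap\bigcup_\nu[b_{2\nu-1},b_{2\nu}]$, and $|\Omega_0|\le r+N\le2r$. An interval $[\alpha,\beta)$ contains $\lceil\beta\rceil-\lceil\alpha\rceil$ integers, so
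\begin{equation}\label{kformula}
k(t)=r+\sum_{\nu=1}^{2N}(-1)^\nu1_{\{t<t_\nu\}}.
\end{equation}
Hence $k=r$ outside $[-1/5,1/5]$, the mean of $k$ is $r$, and its total variation is at most $2N$.

We shall take $r$ samples per unit length. The sets where the multiplicity is in excess or in deficit are
\begin{equation}\label{levels}
E_p:=\{t:\ k(t)>r+p\},\qquad D_q:=\{t:\ k(t)<r-q\},\qquad p,q\ge0 .
\end{equation}
They are finite unions of intervals in $[-1/5,1/5]$, and $\sum_p|E_p|=\sum_q|D_q|$ because $k$ has mean $r$. Each endpoint of one of their components accounts for one unit of the variation of $k$. So these sets have at most $N$ components altogether.

If $k$ is not constant, let $p_0$ and $q_0$ be the largest indices with $E_{p_0}$ and $D_{q_0}$ nonempty. All sets with smaller indices are nonempty too, and therefore
\begin{equation}\label{room}
p_0+q_0\le N-2<r .
\end{equation}

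\subsection{Coupling operators}

In this subsection $E_0,\dots,E_{p_0}$ and $D_0,\dots,D_{q_0}$ are arbitrary finite unions of intervals in $[-1/5,1/5]$. They need not be nested. Let $w=(w_0,\dots,w_{p_0+q_0})$ be a family of finite real cosine sums,
\[
w_m(x)=\sum_{0<\theta<2/5}c_{m,\theta}\cos(2\pi\theta x),\qquad\|w\|:=\sum_{m,\theta}|c_{m,\theta}| .
\]
Its \emph{coupling operator} $\mathcal C_w:\bigoplus_pL^2(E_p)\to\bigoplus_qL^2(D_q)$ is
\begin{equation}\label{coupling}
(\mathcal C_wg)_q(t):=\sum_{p,\theta}c_{p+q,\theta}\,\frac{g_p(t-\theta)+g_p(t+\theta)}2,\qquad t\in D_q .
\end{equation}
The coefficient $c_{m,\theta}$ multiplies an operator of norm at most $1$, so $\|\mathcal C_w\|\le\|w\|$.

The following lemma is the core of the proof. Its bound does not involve the lengths of the intervals.

\begin{lemma}\label{peel}
Suppose that the sets $E_p$ and $D_q$ have at most $n$ components altogether, and that $\sum_p|E_p|=\sum_q|D_q|$. Then there is $w$ such that $\mathcal C_w$ is invertible,
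\[
\|\mathcal C_w^{-1}\|\le1\qquad\text{and}\qquad\|w\|\le h_n:=66^{2^n-1}.
\]
If all endpoints lie in $\rho\Z$ for some $\rho>0$, then all frequencies $\theta$ in $w$ can be taken in $2^{-n}\rho\Z$.
\end{lemma}

\begin{proof}
We use induction on $n$. If all the sets are empty, take $w=0$. Otherwise both families contain a nonempty set. After discarding empty sets with the highest indices, we may assume that $E:=E_{p_0}$ and $D:=D_{q_0}$ are nonempty.

\medskip\noindent\textbf{Step 1. Matching end segments.}
Let $[\alpha_-,\alpha_+]$ and $[\beta_-,\beta_+]$ be the convex hulls of $E$ and $D$. For $\theta\ge0$, put
\[
\ell_+:=\max\{\beta_+-\alpha_--\theta,0\},\qquad\ell_-:=\max\{\alpha_+-\beta_--\theta,0\},
\]
and
\begin{align*}
E^\theta&:=(\alpha_-,\alpha_-+\ell_+)\cup(\alpha_+-\ell_-,\alpha_+),\\
D^\theta&:=(\beta_+-\ell_+,\beta_+)\cup(\beta_-,\beta_-+\ell_-).
\end{align*}
Call $\theta$ \emph{feasible} if the two segments of $E^\theta$ are disjoint and lie in $E$, and the two segments of $D^\theta$ are disjoint and lie in $D$.

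If $E$ is a single interval, its condition reads $\ell_++\ell_-\le|E|$. Otherwise it says that $\ell_+$ and $\ell_-$ are at most the lengths of the leftmost and rightmost components of $E$, respectively. The condition for $D$ has the same form, with $\ell_+$ and $\ell_-$ exchanged. These inequalities are closed in $\theta$ and hold for large $\theta$. They fail at $\theta=0$, where
\[
\ell_++\ell_-\ge(\alpha_+-\alpha_-)+(\beta_+-\beta_-)>|E| .
\]

Fix the smallest feasible $\theta$. It is positive, and one of the inequalities is an equality. Hence $E^\theta$ or $D^\theta$ covers a whole component. In particular, $\ell_+$ or $\ell_-$ is positive, so $\theta<2/5$. If all endpoints lie in $\rho\Z$, the equality shows that $\theta\in\frac12\rho\Z$.

Up to null sets, the conditions $t\in D$ and $t-\theta\in E$ hold exactly when $t\in(\beta_+-\ell_+,\beta_+)$. In that case $t-\theta$ runs through $(\alpha_-,\alpha_-+\ell_+)$. Similarly, the conditions $t\in D$ and $t+\theta\in E$ match the other two segments. Therefore
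\[
g\mapsto1_D\cdot\big(g(\cdot-\theta)+g(\cdot+\theta)\big)
\]
maps $L^2(E^\theta)$ unitarily onto $L^2(D^\theta)$ and vanishes on $L^2(E\setminus E^\theta)$.

Let $w^0_{p_0+q_0}(x):=2\cos(2\pi\theta x)$, and let $w^0_m:=0$ for all other $m$. The only pair $(p,q)$ with $p+q=p_0+q_0$ is $(p_0,q_0)$. So $\mathcal C_{w^0}$ maps $H_1:=L^2(E^\theta)$ unitarily onto $H_1':=L^2(D^\theta)$ and vanishes on the orthogonal complement of $H_1$.

\medskip\noindent\textbf{Step 2. The remaining sets.}
Replace $E$ by $E\setminus E^\theta$ and $D$ by $D\setminus D^\theta$, and keep all the other sets. The total measures are still equal. No component has been split and at least one has disappeared. If the old endpoints lie in $\rho\Z$, the new ones lie in $\frac12\rho\Z$.

The induction hypothesis gives a family $w'$ for the new sets with $\|w'\|\le h:=h_{n-1}$. Let $\mathcal C_{w'}$ denote its coupling operator on the \emph{original} sets. It has norm at most $h$. Its block between the orthogonal complements of $H_1$ and $H_1'$ is the coupling operator for the new sets, whose inverse has norm at most $1$.

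Apply Lemma \ref{schur} with $\mathcal V=\mathcal C_{w^0}$, $\mathcal G=\mathcal C_{w'}$ and $\eta=1/(16h^2)$. The family
\[
w:=\frac2\eta\,(w^0+\eta w')
\]
then satisfies $\|\mathcal C_w^{-1}\|\le1$ and $\|w\|\le64h^2+2h\le66h^2=h_n$. The assertion about the frequencies also follows by induction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}

We keep the notation of Subsection \ref{folding}. We first solve a model problem in which the exponentials on each fiber are replaced by polynomials. We then transfer the solution to $S$.

Let $\omega(u):=\prod_{l=1}^r(u-l)$. For $0\le m<2r$, let $\chi_m$ be the polynomial part of $u^{m-r}\omega(u)$. Thus $\chi_m$ is monic of degree $m$, and
\begin{equation}\label{horner}
\chi_{r+p}(u)=u^p\omega(u)\qquad(p\ge0).
\end{equation}
The coefficients of $\chi_m$ are at most $(r+1)!$ in modulus. So $\chi_m$ and its first two derivatives have admissible bounds on $[0,r+1]$. Put
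\[
H:=\bigoplus_{m=0}^{2r-1}L^2(\{k>m\}).
\]
An element $g\in H$ represents the family of polynomials $\sum_mg_m(t)\chi_m$, of degree less than $k(t)$. For an array of points $u_{n,l}\in[0,r+1]$, where $n\in\Z$ and $1\le l\le r$, define
\begin{equation}\label{model}
\mathcal T:H\to\ell^2(\Z\times\{1,\dots,r\}),\qquad
(\mathcal Tg)_{n,l}:=\sum_m\check g_m(n)\,\chi_m(u_{n,l}).
\end{equation}
If the numbers $\chi_m(u_{n,l})$ in \eqref{model} are replaced by any numbers of modulus at most $\beta$, the resulting operator has norm at most $2r\beta$, by Parseval's identity. In particular, $\|\mathcal T\|\lesssim1$.

\begin{lemma}\label{modellemma}
There are a positive integer $L\lesssim1$ and points $u_{n,l}\in[0,r+1]\cap L^{-1}\Z$ such that $\mathcal T$ is invertible and $\|\mathcal T^{-1}\|\lesssim1$. If all $t_\nu$ lie in $M^{-1}\Z$ for a positive integer $M$, then $u_{n,l}$ can be taken $2^NM$-periodic in $n$.
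\end{lemma}

\begin{proof}
\textbf{Step 1. The unperturbed array $u_{n,l}=l$.}
Define an invertible $r\times r$ matrix $W$ by
\[
(Wz)_q:=\sum_{l=1}^r\frac{l^qz_l}{\omega'(l)},\qquad0\le q<r .
\]
By the residue theorem, $\sum_ll^q\chi_m(l)/\omega'(l)$ is the coefficient of $u^{-1}$ in the expansion of $u^q\chi_m(u)/\omega(u)$ at infinity. This function equals $u^{q+m-r}+O(u^{q-r-1})$, and $q-r-1\le-2$. Hence
\begin{equation}\label{duality}
\sum_{l=1}^r\frac{l^q\chi_m(l)}{\omega'(l)}=
\begin{cases}1,&m=r-1-q,\\0,&\text{otherwise.}\end{cases}
\end{equation}

Let $\mathcal W:\ell^2(\Z\times\{1,\dots,r\})\to\bigoplus_{q=0}^{r-1}L^2(\T)$ apply $W$ for each $n$ and then invert $g\mapsto\check g$ for each $q$. It is invertible, and $\|\mathcal W\|\lesssim1$. Let $\mathcal T_0$ be the operator \eqref{model} for $u_{n,l}=l$, and put $\mathcal V:=\mathcal W\mathcal T_0$. By \eqref{duality}, $(\mathcal Vg)_q=g_{r-1-q}$. So $\mathcal V$ maps
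\[
H_1:=\bigoplus_{m<r}L^2(\{k>m\})\quad\text{unitarily onto}\quad H_1':=\bigoplus_{q<r}L^2(\{k\ge r-q\}).
\]
By \eqref{levels}, the orthogonal complements of these spaces are
\[
H_2=\bigoplus_pL^2(E_p)\qquad\text{and}\qquad H_2'=\bigoplus_qL^2(D_q),
\]
where the $p$-th component of $H_2$ is $g_{r+p}$. The operator $\mathcal V$ vanishes on $H_2$. If $k$ is constant, both complements are zero and the lemma holds with $L=1$. Assume from now on that $k$ is not constant.

\medskip\noindent\textbf{Step 2. Moving the points.}
Apply Lemma \ref{peel} to the sets \eqref{levels}, with at most $N$ components. It gives $w_0,\dots,w_{p_0+q_0}$ with $\|w\|\lesssim1$. In view of \eqref{room}, we can set $w_m:=0$ for $p_0+q_0<m<r$ and define real numbers $v_l(n)$ by the Vandermonde system
\begin{equation}\label{moments}
\sum_{l=1}^rl^mv_l(n)=w_m(n),\qquad0\le m<r .
\end{equation}
The entries of the inverse matrix are coefficients of the Lagrange polynomials for the points $1,\dots,r$. Hence $|v_l(n)|\lesssim1$.

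For a small $\eta>0$, put
\[
L:=\lceil\eta^{-2}\rceil,\qquad u_{n,l}:=L^{-1}\big\lfloor L\big(l+\eta v_l(n)\big)\big\rfloor .
\]
These points lie in $[0,r+1]$ once $1/\eta$ exceeds an admissible constant. They differ from $l+\eta v_l(n)$ by at most $\eta^2$. Taylor's formula gives
\[
\big|\chi_m(u_{n,l})-\chi_m(l)-\eta v_l(n)\chi_m'(l)\big|\lesssim\eta^2 .
\]
Consequently,
\begin{equation}\label{expansion}
\mathcal W\mathcal T=\mathcal V+\eta\mathcal G+\mathcal R,\qquad\|\mathcal G\|\lesssim1,\quad\|\mathcal R\|\lesssim\eta^2,
\end{equation}
with constants independent of $\eta$, where
\[
\mathcal Gg:=\mathcal W\Big(\sum_m\check g_m(n)\,v_l(n)\,\chi_m'(l)\Big)_{n,l}.
\]

\medskip\noindent\textbf{Step 3. The first-order coupling.}
By \eqref{horner}, $\chi_{r+p}'(l)=l^p\omega'(l)$. Let $g\in H_2$ and $q\le q_0$. By \eqref{room} and \eqref{moments}, the $q$-th component of $\mathcal Gg$ has Fourier coefficients
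\[
\sum_{p\le p_0}\check g_{r+p}(n)\sum_{l=1}^rl^{p+q}v_l(n)=\sum_{p\le p_0}w_{p+q}(n)\,\check g_{r+p}(n).
\]
Multiplying $\check g(n)$ by $\cos(2\pi\theta n)$ replaces $g$ by the average of its translates by $\pm\theta$ modulo $1$. Since $E_p,D_q\subset[-1/5,1/5]$ and $\theta<2/5$, the reduction modulo $1$ has no effect on $D_q$. Thus $\mathcal G_{22}$ is exactly the operator $\mathcal C_w$ in \eqref{coupling}, and $\|\mathcal G_{22}^{-1}\|\le1$.

Choose $1/\eta$ admissible and so large that Lemma \ref{schur} applies and $\|\mathcal R\|\le\eta/4$. By \eqref{expansion}, $\mathcal W\mathcal T$ is invertible with an inverse of norm at most $4/\eta$. Hence $\|\mathcal T^{-1}\|\le4\|\mathcal W\|/\eta\lesssim1$, and $L\lesssim1$.

Finally, suppose that all $t_\nu\in M^{-1}\Z$. By \eqref{kformula} and Lemma \ref{peel}, all frequencies $\theta$ lie in $(2^NM)^{-1}\Z$. So $w_m(n)$, $v_l(n)$ and $u_{n,l}$ are $2^NM$-periodic in $n$.
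\end{proof}

\bigskip\noindent\textbf{Proof of Theorem \ref{main}.}
Merging intervals that touch only decreases $N$, so we may assume that $S$ has exactly $N$ components. Normalize $S$ as in Subsection \ref{folding}, and fix $L$ and $u_{n,l}$ from Lemma \ref{modellemma}.

Let $R$ be a large integer, to be chosen below, and put $\varepsilon:=10L/R$. We require $4r\varepsilon\le1$. Take $y$ and $\gamma$ from Lemma \ref{bohr} for the set $\Omega_0$ containing all fibers. Define
\begin{equation}\label{nodes}
\lambda_{n,l}:=n+Lu_{n,l}\,y,\qquad n\in\Z,\quad1\le l\le r .
\end{equation}
Let $\cA$ be the sampling operator \eqref{operator} for this indexed family.

\medskip\noindent\textbf{Step 1. The samples in terms of fibers.}
For $j\in\Omega_0$, write $jy=\delta_j\pmod1$ with $|\delta_j|<1/R$, and put
\[
z_j(t):=2\pi iL(ty+\delta_j),\qquad t\in\T .
\]
Then
\begin{equation}\label{zbounds}
|z_j(t)|\le\varepsilon,\qquad|z_j(t)-z_{j'}(t)|\ge\gamma\quad(j\ne j').
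\end{equation}
Since $n$ and $Lu_{n,l}$ are integers,
\[
e\big((t+j)\lambda_{n,l}\big)=e(nt)\exp\big(z_j(t)u_{n,l}\big).
\]
For $\phi\in L^2(S)$, expanding the last exponential gives
\begin{equation}\label{series}
(\cA\phi)_{n,l}=\sum_{m=0}^\infty\frac{u_{n,l}^m}{m!}\,\check d_m(n),\qquad
d_m(t):=\sum_{j\in F(t)}\phi(t+j)\,z_j(t)^m .
\end{equation}

Define $\mathcal U:L^2(S)\to H$ by $\mathcal U\phi:=g$, where
\begin{equation}\label{Udef}
\sum_{m<k(t)}g_m(t)\chi_m(u)=\sum_{m<k(t)}d_m(t)\frac{u^m}{m!}.
\end{equation}
The change of basis in \eqref{Udef} and its inverse are triangular matrices of size at most $2r$ with admissible norms, independently of $R$. In particular,
\begin{equation}\label{dg}
\Big\|\max_{m<k(\cdot)}|d_m|\Big\|_{L^2(\T)}\lesssim\|\mathcal U\phi\|.
\end{equation}
For each $t$, the map $(\phi(t+j))_{j\in F(t)}\mapsto(d_m(t))_{m<k(t)}$ is a square Vandermonde matrix. By \eqref{zbounds}, its entries are at most $1$ in modulus. The entries of its inverse are coefficients of Lagrange polynomials, so they are at most $(2/\gamma)^{2r}$. Therefore $\mathcal U$ is invertible, and
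\begin{equation}\label{Ubounds}
\|\mathcal U\|\lesssim1,\qquad\|\mathcal U^{-1}\|\lesssim\gamma^{-2r}.
\end{equation}

\medskip\noindent\textbf{Step 2. The tail of the series.}
We must bound the terms of \eqref{series} with $m\ge k(t)$ in terms of $\mathcal U\phi$, with a constant that does not involve $\gamma$. Fix $t$ with $k=k(t)\ge1$, and write
\[
\prod_{j\in F(t)}(z-z_j(t))=z^k-\sum_{s<k}c_sz^s .
\]
By \eqref{zbounds},
\[
\sum_{s<k}|c_s|\le(1+\varepsilon)^k-1\le4r\varepsilon\le1 .
\]
The numbers $d_m(t)$ obey the recurrence $d_{m+k}=\sum_{s<k}c_sd_{m+s}$. Induction on $m$ gives
\begin{equation}\label{tail}
|d_m(t)|\le4r\varepsilon\max_{s<k(t)}|d_s(t)|\qquad\text{for all }m\ge k(t).
\end{equation}
If $k(t)=0$, all $d_m(t)$ vanish.

By \eqref{model}, \eqref{series} and \eqref{Udef}, the difference $\cA\phi-\mathcal T\mathcal U\phi$ is the series \eqref{series} with $d_m$ replaced by $d_m1_{\{k\le m\}}$. Using Parseval's identity, \eqref{dg} and \eqref{tail}, we get
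\[
\|\cA\phi-\mathcal T\mathcal U\phi\|\le\sqrt r\sum_{m=0}^\infty\frac{(r+1)^m}{m!}\big\|d_m1_{\{k\le m\}}\big\|_{L^2(\T)}\lesssim\varepsilon\,\|\mathcal U\phi\|.
\]
Thus $\cA=(\mathcal T+\mathcal R')\,\mathcal U$ with $\|\mathcal R'\|\lesssim L/R$, where the constant does not depend on $R$.

\medskip\noindent\textbf{Step 3. Conclusion.}
Since $L$ and $\|\mathcal T^{-1}\|$ are admissible, we can choose an admissible $R$ such that $4r\varepsilon\le1$ and $\|\mathcal R'\|\,\|\mathcal T^{-1}\|\le1/2$. Then $\cA$ is bounded and invertible. For this $R$, the number $\gamma^{-2r}=(4r^2R^{2r+1})^{2r}$ is admissible. By \eqref{Ubounds},
\[
\kappa(\cA)\le3\,\kappa(\mathcal T)\,\kappa(\mathcal U)\lesssim1 .
\]
The points \eqref{nodes} are distinct because $\cA$ is onto. This proves the first assertion.

Now suppose that the original set has integer endpoints and measure $M$. It was dilated by $r/M$, so all $t_\nu$ lie in $M^{-1}\Z$. By Lemma \ref{modellemma}, the set \eqref{nodes} has period $2^NM$. Undoing the dilation multiplies the nodes by $r/M$, which gives the period $2^Nr$. This integer divides $T_N$. \qed

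\section{Proofs of Theorems \ref{lower} and \ref{matrices} and Corollary \ref{cor}}\label{sec4}

For a separated set $\Lambda\subset\R$, let
\[
D^+(\Lambda):=\lim_{\ell\to\infty}\ \ell^{-1}\max_x\big|\Lambda\cap[x,x+\ell]\big| .
\]
We use two classical facts; see also \cite{OU}.
\begin{itemize}
\item[(a)] (Landau \cite{Landau}.) If $S$ is a finite union of bounded intervals and $\cA_{S,\Lambda}$ is bounded and onto, then $\Lambda$ is separated and $D^+(\Lambda)\le|S|$.
\item[(b)] (Kahane \cite{Kahane}, Beurling.) If $J$ is a bounded interval, $\Lambda$ is separated and $D^+(\Lambda)<|J|$, then $\cA_{J,\Lambda}$ is onto.
\end{itemize}

\medskip\noindent\textbf{Proof of Theorem \ref{lower}.}
Write $S=S_N$ and $Y:=[0,N^2)\setminus S$. Then $Y-1\subset S$, and $Y$ meets every interval of length at most $N$ in measure at most $1$.

Fix $1<\delta<N$ and let $J:=[0,N^2-\delta]$. By (a), $D^+(\Lambda)\le N^2-N<|J|$. Apply (b) to $\Lambda$ with one point added. This gives $\psi\in L^2(J)$ with $\|\psi\|=1$ and $\cA_{J,\Lambda}\psi=0$.

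Translating a function multiplies each of its samples by a unimodular number. So for $0\le\tau\le\delta$, the function $\psi_\tau:=\psi(\cdot-\tau)$ is supported in $[0,N^2]$ and all its samples on $\Lambda$ vanish. By Fubini's theorem,
\[
\int_0^\delta\|1_Y\psi_\tau\|^2\,d\tau=\int|\psi(\xi)|^2\,\big|Y\cap[\xi,\xi+\delta]\big|\,d\xi\le1 .
\]
Choose $\tau$ with $\|1_Y\psi_\tau\|^2\le1/\delta$, and put $\phi:=1_S\psi_\tau$. Then $\|\phi\|^2\ge1-1/\delta$.

The samples of $\phi$ are those of $-1_Y\psi_\tau$. The latter function is a translate of a function in $L^2(S)$, because $Y-1\subset S$. Hence
\[
\sigma_{\min}^2(1-1/\delta)\le\|\cA_{S,\Lambda}\phi\|^2\le\sigma_{\max}^2/\delta .
\]
So $\kappa^2\ge\delta-1$. Letting $\delta\to N$ completes the proof. \qed

\bigskip
The link between matrices and periodic sampling is the following standard lemma. An identity of this kind for a single block is also the starting point of \cite{CLZ}.

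\begin{lemma}\label{periodic}
Let $S=\Omega+[0,1)$ and $\Lambda=\X+\Z$. Then $\cA_{S,\Lambda}$ is invertible if and only if $\bA_{\Omega,\X}$ is square and invertible. In that case they have the same condition number.
\end{lemma}

\begin{proof}
For $x\in\X$ and $n\in\Z$,
\[
(\cA_{S,\Lambda}\phi)_{x+n}=\int_0^1e(nt)\,e(xt)\sum_{j\in\Omega}e(jx)\,\phi(t+j)\,dt .
\]
The functions $e((n+x)t)$, $n\in\Z$, form an orthonormal basis of $L^2[0,1]$ for each $x$. So, up to unitary factors, $\cA_{S,\Lambda}$ is multiplication by the constant matrix $\bA_{\Omega,\X}$ on $L^2([0,1];\mathbb C^\Omega)$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{matrices}.}
(i) Let $S=\Omega+[0,1)$. The set $T_N^{-1}S$ has integer endpoints, so Theorem \ref{main} gives a $T_N$-periodic set $\Lambda_0$ for it. Then $\Lambda:=T_N^{-1}\Lambda_0$ has period $1$, and $\kappa(\cA_{S,\Lambda})\le K_N$. Now apply Lemma \ref{periodic} with $\X=\Lambda\cap[0,1)$.

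(ii) Move every endpoint outward to the nearest multiple of $T_N$. This gives a set $\Omega'\supset\Omega$ with at most $N$ blocks and $|\Omega'|\le M+2NT_N$. Take $\X$ from (i) for $\Omega'$. Deleting columns neither increases $\sigma_{\max}$ nor decreases $\sigma_{\min}$.

(iii) Here $\Omega+[0,1)=mS_N$. If $\bA_{\Omega,\X}$ is invertible, apply Lemma \ref{periodic} and Theorem \ref{lower}. Otherwise $\kappa=\infty$. \qed

\bigskip\noindent\textbf{Proof of Corollary \ref{cor}.}
The columns of $\bA_{\Omega,\X}$ have norm $|\X|^{1/2}$, so $\sigma_{\min}\ge|\X|^{1/2}/K_N$. For $Q\in\Pi_\Omega$, the vector $(P-Q)|_\X$ is an orthogonal projection of $(f-Q)|_\X$. Hence
\[
\|P-Q\|_{L^2[0,1]}\le K_N|\X|^{-1/2}\,\big\|(f-Q)|_\X\big\|_2\le K_N\|f-Q\|_\infty .
\]
The triangle and Cauchy--Schwarz inequalities finish the proof. \qed

\section{Concluding Remarks}\label{sec5}

Theorems \ref{main} and \ref{lower} show that the best attainable condition number, in the worst case over unions of $N$ intervals, is finite and lies between $\sqrt{N-1}$ and $\exp(C^N)$. We have not determined its true growth, and we do not expect the upper bound to be sharp. The double exponential has two sources. The bound in Lemma \ref{peel} is squared at each step. In addition, the Vandermonde matrices of Section \ref{Section3label} have size up to $2\cdot100^N$. A polynomial bound would have to avoid both losses.

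For matrices, we obtain a square matrix only under the divisibility condition of Theorem \ref{matrices}(i), and otherwise use a bounded number of extra nodes. Whether these nodes can always be removed remains open.

\appendix
\section*{Appendix A. Proofs of Lemmas \ref{dirichlet} and \ref{bohr}}

\textbf{Proof of Lemma \ref{dirichlet}.}
Dilate $S$ so that $|S|=N$, and let $a_1,\dots,a_{2N}$ be its endpoints in increasing order. Thus $\sum_\nu(-1)^\nu a_\nu=N$. Write $\{x\}$ for the fractional part of $x$. To each integer $s\ge0$, assign the data
\[
\big(\lfloor5\{sa_\nu\}\rfloor\big)_{\nu=1}^{2N}\qquad\text{and}\qquad\sum_{\nu=1}^{2N}(-1)^\nu\{sa_\nu\}.
\]
The last sum is an integer in $(-N,N)$, so the data take at most $(2N-1)25^N$ values. Hence two integers $0\le s'<s''\le(2N-1)25^N$ have the same data. Put
\[
t_\nu:=\{s''a_\nu\}-\{s'a_\nu\},\qquad b_\nu:=\lfloor s''a_\nu\rfloor-\lfloor s'a_\nu\rfloor,\qquad r:=(s''-s')N .
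\]
Then $(s''-s')a_\nu=b_\nu+t_\nu$, $|t_\nu|<1/5$ and $\sum_\nu(-1)^\nu t_\nu=0$. Finally, $N\le r\le2N^225^N\le100^N$. \qed

\bigskip\noindent\textbf{Proof of Lemma \ref{bohr}.}
Partition $[0,1/R)$ according to the value of $(\lfloor R\{jx\}\rfloor)_{j\in\Omega_0}$. There are at most $R^{2r}$ classes, so one class $Z$ has measure at least $R^{-2r-1}$. Fix $x_0\in Z$. Every $y\in Z-x_0$ satisfies $|y|<1/R$ and $\dist(jy,\Z)<1/R$ for all $j\in\Omega_0$.

For each pair $j\ne j'$, the set of $y\in\T$ with $\dist((j-j')y,\Z)<\gamma$ has measure $2\gamma$. There are fewer than $2r^2$ unordered pairs. The union of these sets therefore has measure less than $4r^2\gamma=R^{-2r-1}$, and it cannot cover $Z-x_0$. \qed

\makeatletter
\@namedef{r@Section3label}{{3}{}}
\makeatother

\end{document}
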